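\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem*{notation}{Notation}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\newcommand\Sc{\mathrm{Sc}}
\newcommand\rr{\mathbb{R}}
\newcommand\res{\mathbin{\llcorner}}
\newcommand\ep{\epsilon}

\begin{document}

\title[Scalar curvature and the PMT for metric spaces]{Scalar curvature lower bounds and the positive mass theorem for metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a lower scalar curvature bound for oriented metric spaces (integral current spaces) by means of a sharpened Besicovitch inequality. In every dimension $n\ge3$, and with no spin assumption, we prove that it agrees with the classical bound on smooth manifolds, that it passes to arbitrarily singular limits under volume preserving intrinsic flat convergence, and that it implies the positive mass theorem with no regularity assumed outside the asymptotically flat end. We also prove a regularity theorem: a H\"older continuous Riemannian metric that satisfies the bound is $W^{1,2}$ in harmonic coordinates. It follows that for H\"older metrics the condition is local, and that it is equivalent both to a distributional bound and to uniform approximability by smooth metrics with almost the same bound. This addresses the problem, raised by D.~Lee, M.~Gromov, and C.~Sormani, of finding an analog of Alexandrov's theory for scalar curvature.
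\end{abstract}

\maketitle

\section{Introduction}

Lower bounds on sectional curvature and on Ricci curvature make sense for metric spaces, through the theories of Alexandrov and of Lott--Sturm--Villani. Each of these definitions reduces to the usual one on a smooth manifold, survives passage to singular limits, and is strong enough to prove central theorems of the smooth theory. D.~Lee \cite{Lee} asks for a theory of this kind for scalar curvature and proposes the positive mass theorem as a test. M.~Gromov \cite{Gromov-billiards,Gromov-lectures} and C.~Sormani \cite{Sormani} ask for a condition that holds on intrinsic flat limits. Building on work of P.~Miao \cite{Miao}, Lee proved the following.

\begin{thm}[\cite{Lee}]\label{lee}
Suppose that $n<8$ or that $M^n$ is spin, and let $g$ be a complete asymptotically flat Lipschitz metric on $M$. Suppose that, off a bounded set whose $n/2$-dimensional lower Minkowski content vanishes, $g$ is bounded in $C^2$ and $R_g\ge0$. Then every end has nonnegative mass.
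\end{thm}

Much more is now known. The smooth theorem holds in all dimensions \cite{BW}. Lee's conjecture that $n/2$ may be replaced by $n-1$ was settled in \cite{JSZ}. There are positive mass theorems for Sobolev metrics with distributional curvature \cite{LL,Hafemann,LLS}, for $L^\infty$ metrics that are smooth off a set of codimension greater than $3-2/n$ \cite{KWW}, and for continuous metrics on $\rr^3$ or close to the Euclidean metric \cite{MY-mass,BG-mass}. For continuous metrics, weak bounds have been defined using mean convex cubes \cite{Gromov-billiards}, Ricci flow \cite{BG}, and inverse mean curvature flow \cite{FGP}. All of these start from a metric tensor on a manifold. The comparison of volumes of small balls (see \cite{WW}) makes sense more generally, but it can be lost in the limit \cite{BDS}.

In this article we introduce a condition, written $\Sc\ge\kappa$, that refers only to a distance function and an orientation. It is stated in Section \ref{definitions}. Throughout, $n\ge3$ is arbitrary and there is no spin assumption. First, the condition has the correct meaning on smooth manifolds.

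\begin{thm}\label{smooth}
A complete oriented smooth Riemannian manifold satisfies $\Sc\ge\kappa$ if and only if $R_g\ge\kappa$.
\end{thm}

Second, the condition is closed. Neither the spaces in the sequence nor their limit need be manifolds.

\begin{thm}\label{limits}
Let $X_j$ be oriented $n$-spaces with $\Sc\ge\kappa_j$, where $\kappa_j\to\kappa$. If $X_j$ converges with volume to an oriented $n$-space $X$, for example in the volume preserving intrinsic flat sense, then $X$ satisfies $\Sc\ge\kappa$.
\end{thm}

The convergence of volumes cannot be omitted \cite{KS}. For smooth limits under related kinds of convergence, see \cite{MY-weak,MY-measure}. Third, the condition passes Lee's test.

\begin{thm}\label{pmt}
If an oriented $n$-space satisfies $\Sc\ge0$, then each of its asymptotically flat ends has nonnegative mass.
\end{thm}

Outside the chosen end, the space may have arbitrary other ends and need not be a manifold anywhere. Finally, we identify the condition completely for H\"older metrics. The main point here is a gain of one derivative. A \emph{Morrey metric} is a continuous $W^{1,2}_{\mathrm{loc}}$ metric such that $\int_{B_r}|\partial g|^2=O(r^{n-2+\beta})$, locally uniformly, for some $\beta>0$.

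\begin{thm}\label{holder}
Let $g$ be a complete $C^{0,\alpha}_{\mathrm{loc}}$ metric, $0<\alpha<1$, on an oriented smooth manifold $M^n$. The following are equivalent.
\begin{enumerate}
\item[(a)] $(M,g)$ satisfies $\Sc\ge\kappa$.
\item[(b)] Every point has a neighborhood on which $\Sc\ge\kappa$.
\item[(c)] For some $C^1$ diffeomorphism $\Psi$ of $M$, the metric $\Psi_*g$ is a Morrey metric whose distributional scalar curvature is at least $\kappa$.
\item[(d)] On each relatively compact open set, $g$ is a uniform limit of smooth metrics $g_j$ with $R_{g_j}\ge\kappa-1/j$.
\end{enumerate}
When these hold, $g$ is a Morrey metric in every harmonic chart. If $g$ is a Morrey metric to begin with (for example, Lipschitz, or $W^{1,p}_{\mathrm{loc}}$ with $p>n$), then one can take $\Psi$ to be the identity.
\end{thm}

The implication from (b) to (a) is an analog of Toponogov's globalization theorem. To illustrate how the results combine, suppose that closed manifolds with $R\ge\kappa$ and arbitrary topology converge, in the volume preserving intrinsic flat sense, to a H\"older metric on a closed manifold $M$. Then the limit is $W^{1,2}$ in harmonic coordinates, its scalar curvature is a measure, and it is a uniform limit of smooth metrics on $M$ itself with $R\ge\kappa-o(1)$. In particular, if $\kappa>0$, every topological obstruction to positive scalar curvature applies to $M$.

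The proof of Theorem \ref{smooth} uses the dimension descent of R.~Schoen and S.-T.~Yau \cite{SY} with Gromov's $\mu$-bubbles \cite{Gromov-lectures}. Its central device is a nested family of bubbles whose normal speed enters both the curvature identity and the coarea formula. That device, and the idea of keeping the map away from its target near singularities of the bubbles, appear in the degree estimate of \cite{OpenAI}, and we claim no novelty for them. The treatment of singularities descends from \cite{BHHSZ,BW,BZ}. We give a full proof because we need a sharp local form with a variable scale. What is new here is the definition and the theory of singular spaces that follows from it.

We do not prove a compactness theorem, Theorem \ref{pmt} has no rigidity statement, and we establish locality only for H\"older metrics. We expect the last restriction to be unnecessary.

\begin{conj}
Conditions \textup{(a)} and \textup{(b)} are equivalent for every oriented $n$-space. They are equivalent to \textup{(d)} for every complete continuous Riemannian metric.
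\end{conj}

\section{Definitions}\label{definitions}

We use the metric currents of Ambrosio and Kirchheim \cite{AK}, in the local form of \cite{LW}. An $n$-current acts on tuples $(f,\pi)=(f,\pi_1,\ldots,\pi_n)$ of Lipschitz functions, which play the role of the forms $f\,d\pi_1\wedge\cdots\wedge d\pi_n$.

\begin{defin}
An \emph{oriented $n$-space} is a complete separable metric space $X$ together with a locally integral $n$-current $T$ without boundary, whose mass measure $\mu=\|T\|$ is finite on bounded sets. We say that $(X_j,T_j)$ \emph{converges with volume} to $(X,T)$ if all of these spaces embed isometrically in one complete separable metric space $Z$ so that $T_j\to T$ weakly and $\int f\,d\mu_j\to\int f\,d\mu$ for each bounded continuous $f$ with bounded support.
\end{defin}

A connected oriented manifold with a complete continuous Riemannian metric is an oriented $n$-space, and $\mu$ is its volume measure. Intrinsic flat convergence together with convergence of the total masses implies convergence with volume, by \cite[Theorem 4.2]{SW} and the lower semicontinuity of mass on open sets.

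\begin{defin}
An \emph{asymptotically flat end} of $X$ is a closed subset $E$, whose bounded subsets are relatively compact, with a homeomorphism $z:E\to\{|z|\ge1\}\subset\rr^n$ satisfying the following. The set $\{|z|>1\}$ is open in $X$. On it, $T$ is given by integration, and the distance is locally that of a $C^2$ metric $g=\delta+h$ with integrable scalar curvature and
\[ |h|+|z||\partial h|+|z|^2|\partial\partial h|=O(|z|^{-\tau}),\qquad \tau>\tfrac{n-2}{2}.\]
The \emph{mass} of the end is
\[ m=\frac{1}{2(n-1)|S^{n-1}|}\lim_{r\to\infty}\int_{|z|=r}(\partial_ih_{ij}-\partial_jh_{ii})\frac{z_j}{r}.\]
\end{defin}

We need substitutes for the derivative of a map and the divergence of a vector field. For a Lipschitz map $x:X\to\rr^k$, put
\[ |Dx|(p)=\inf\sum_\alpha|w_\alpha|\Lip(f_\alpha),\]
where the infimum is over all neighborhoods $V$ of $p$ and all ways of writing $x|_V$ as a finite sum $\sum f_\alpha w_\alpha$, with $f_\alpha:V\to\rr$ and $w_\alpha\in\rr^k$. This function is bounded and upper semicontinuous. On a manifold with a continuous metric, let $|dx|_1$ be the sum of the singular values of $dx$. Then $|Dx|\ge|dx|_1$ almost everywhere, with equality everywhere when $x$ is $C^1$.

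For a bounded Lipschitz function $y\ge0$ and a function $\rho\in L^1(\mu)$ with bounded support, put
\[ \Per_y(\rho)=\sup\Big\{\sum_\alpha\partial(T\res\rho)(f_\alpha,\pi^\alpha)\ :\ \sum_\alpha|f_\alpha|\le y,\ \Lip(\pi^\alpha_i)\le1\Big\},\]
the sums being finite. This is the analog of $\int y|\nabla\rho|$. Given a bounded open set $U$ and $q\in L^n(U)$, we call $(y,q)$ \emph{admissible on $U$} if
\begin{equation}\label{admissible}
\int q\rho\,d\mu\le\Per_y(\rho)\quad\text{for all }0\le\rho\in L^{n/(n-1)}(\mu)\text{ vanishing outside }U.
\end{equation}
This says, weakly, that some vector field has length at most $y$ and divergence at least $q$.

Finally, for a bounded continuous $\sigma:\rr^n\to[0,\infty)$, and for $x\in\rr^n$, $\zeta,l\ge0$, and $b\in\rr$, put
\[ J_\sigma(x,\zeta,l,b)=\sup_{\xi\in\rr^n}\ \sigma(x+\zeta\xi)\left[\frac{b+2l|\xi|-\frac12|\xi|^2}{n}\right]_+^n.\]
This function is continuous and is nondecreasing in $l$ and $b$. It is at most $C(l^2+|b|)^n$, and
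\begin{equation}\label{Jlip}
|J_\sigma(x,\zeta,l,b)-J_\sigma(x,\zeta,l,b')|\le C(l^2+|b|+|b'|)^{n-1}|b-b'|.
\end{equation}

\begin{defin}
An oriented $n$-space satisfies $\Sc\ge\kappa$ if
\begin{equation}\label{Sc}
\int_{\rr^n}\sigma\,d\|x_\#(T\res U)\|\le\int_U J_\sigma\Big(x,\zeta,|D\zeta|,\ |Dx|+\tfrac12\zeta^2(y^2-2q-\kappa)\Big)\,d\mu
\end{equation}
whenever $x:X\to\rr^n$ is Lipschitz, $\zeta\ge0$ is Lipschitz with bounded support, $U=\{\zeta>0\}$, the pair $(y,q)$ is admissible on $U$, and $\sigma\ge0$ is bounded and continuous. We say that $\Sc\ge\kappa$ \emph{on an open set} if this holds whenever $\zeta$ is supported in that set.
\end{defin}

The left side of \eqref{Sc} is $\int\sigma(a)|\deg(x|_U,a)|\,da$. If $\zeta$ is scaled down to zero, the right side becomes $\int_U\sigma(x)(|Dx|/n)^n$, and we recover the inequality behind Besicovitch's lower bound for the volume of a cube. Scalar curvature is a correction of order $\zeta^2$. Multiplying distances by $\lambda$ replaces $\kappa$ by $\lambda^{-2}\kappa$.

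Suppose that an open subset of $X$ is a coordinate patch with a continuous metric, on which $T$ is given by integration. Let $Y$ be a continuous vector field with compact support in the patch and bounded divergence. Then \emph{we may use $(y,q)=(|Y|,\Div Y)$ in \eqref{Sc}}. Indeed, by mollification and a fine partition of unity, the $(n-1)$-form dual to $Y$ is approximated by sums $\sum f_\alpha\,d\pi^\alpha$ with $\Lip(\pi_i^\alpha)\le1$ and $\sum|f_\alpha|\le|Y|+\ep$. Hence $(y,\Div Y)$ is admissible whenever $y\ge|Y|+\ep$, and we let $y$ tend to $|Y|$.

For a metric in $C^0\cap W^{1,2}_{\mathrm{loc}}$, the \emph{distributional scalar curvature} \cite{LL} is given in coordinates by
\begin{equation}\label{distr}
R_g=\partial_kV^k+F,\qquad V^k=g^{ij}g^{kl}(\partial_jg_{il}-\partial_lg_{ij}),
\end{equation}
where $F$ is a quadratic form in $\partial g$ with coefficients that are smooth functions of $g$. It acts on compactly supported $C^0\cap W^{1,2}$ densities and depends continuously on $g\in C^0\cap W^{1,2}$. By approximation, it is therefore invariant under changes of coordinates of class $C^1\cap W^{2,2}$.

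\section{Proof of Theorem \ref{smooth}}\label{sec-smooth}

Here we show that $R_g\ge\kappa$ implies $\Sc\ge\kappa$. The converse is a special case of Lemma \ref{todistr} below. The idea is to replace the level sets of the first component of $x$ by a nested family of $\mu$-bubbles. Since the family sweeps out each point at most once, some bubble moves slowly. A slowly moving bubble is strictly stable, so it inherits extra scalar curvature. We cut out its singular set and repeat the argument in one dimension less.

\begin{notation}
The letters $C$ and $c$ denote positive constants that may change from line to line. The weighted scalar curvature of a weight $e^f$ is $S=R-2\Delta f-|\nabla f|^2$.
\end{notation}

\begin{prop}\label{descent}
Let $N$ be a compact oriented smooth Riemannian $k$-manifold with boundary, $k\ge1$. Let $f:N\to\rr$ and $x:N\to\rr^k$ be smooth, let $F>0$ be continuous on $N$, and let $\chi\ge0$ be Lipschitz with $\chi=0$ on $\partial N$. Let $D\subset\rr^k\smallsetminus x(\partial N)$ be compact, and let $\sigma>0$ be continuous on $D$. For $a\in D$, put $r=|x-a|$ and
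\[ P=\chi^2S+r^2-2r|\nabla\chi|-2\chi|dx|_1+2k\chi\,(F/\sigma(a))^{1/k}.\]
If there is a constant $c_0>0$ such that $P\ge c_0$ almost everywhere on $N$ for every $a\in D$, then
\[\int_D\sigma(a)|\deg(x,a)|\,da\le\int_NF.\]
\end{prop}

\begin{proof}
We use induction on $k$. Suppose that the conclusion fails, and write $x=(x_1,x')$ and $a=(t,a')$.

\emph{Step 1: The bubbles.} Replace $\chi$ by $(\chi-s)_+$ for a small $s>0$, and mollify. Since $P$ is nonincreasing in $|\nabla\chi|$ and its other ingredients are uniformly continuous, we obtain a smooth $\chi_0\ge0$ that vanishes near $\partial N$ and for which $P\ge c_0/2$. Choose $\eta>0$ and a collar $\partial N\times[0,4]$ on which $\chi_0=0$ and $\dist(x,D)\ge3\eta$. Put
\[\mathcal C=\partial N\times[1,3],\qquad N_1=N\smallsetminus(\partial N\times[0,1)).\]
Fix a smooth $\theta_0:N\to[0,1]$ that is $0$ on $\partial N\times[0,2]$ and $1$ outside $\partial N\times[0,3]$. From now on $\chi=\chi_0+\delta$, where $\delta>0$ is small. In particular $P\ge c_0/4$ and $\delta|\nabla\theta_0|\le\eta/8$.

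For $t\in\rr$, let $\Omega_t\subset N$ be a set of finite perimeter minimizing
\[ \int_{\partial^*\Omega\smallsetminus\partial N}e^f+\int_\Omega h_te^f,\qquad h_t=\frac{x_1-t}{\chi}.\]
If $t<t'$, comparison with the intersection and the union shows that $\Omega_t\subset\Omega_{t'}$ up to a null set. We use the standard interior regularity theory \cite{Simon,Maggi}. The boundary $\partial\Omega_t$ is smooth away from a closed set of Hausdorff dimension at most $k-8$, which is empty if $k<8$. Moreover, $L^1$ convergence of minimizers implies smooth graphical convergence near the regular points of the limit. On the regular part, with outward normal $\nu$,
\begin{equation}\label{EL}
H+\nu(f)+h_t=0.
\end{equation}

We claim that if $\delta$ is small, independently of $t$, then
\begin{equation}\label{barrier}
\mathcal C\cap\{x_1\le t-\eta\}\subset\operatorname{int}\Omega_t,\qquad \mathcal C\cap\{x_1\ge t+\eta\}\cap\overline{\Omega_t}=\emptyset.
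\end{equation}
Let $p\in\mathcal C$ with $x_1(p)\ge t+\eta$. Then $h_t\ge\eta/(2\delta)$ on a ball $B_{s_0}(p)$ of fixed radius. Let $v(s)$ be the volume of $\Omega_t\cap B_s(p)$. Comparison with $\Omega_t\smallsetminus B_s(p)$ and the isoperimetric inequality give $v^{(k-1)/k}+v/\delta\le Cv'$ for almost every $s<s_0$ with $v(s)>0$. So if $v(s_0/2)>0$, then
\[\frac{s_0}2\le C\int_0^{|N|}\frac{dv}{v^{(k-1)/k}+v/\delta},\]
which is false for small $\delta$. The other half of \eqref{barrier} is symmetric.

Let $(t,a')\in D$, and let $\omega$ be a $(k-1)$-form on $\rr^{k-1}$ with integral $1$, supported in $B_\eta(a')$. (Take $\omega=1$ if $k=1$.) Let $\lambda$ be a smooth function equal to $1$ on $(-\infty,t-\eta]$ and to $0$ on $[t+\eta,\infty)$. By \eqref{barrier}, the form $(1_{\Omega_t}-\lambda(x_1))\,x'^*\omega$ vanishes on $\mathcal C$. Stokes' theorem gives
\begin{equation}\label{degree}
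\int_{\partial\Omega_t\cap N_1}x'^*\omega=\int_{N_1}x^*(d\lambda\wedge\omega)=-\deg(x,(t,a')).
\end{equation}

\emph{Step 2: A slow bubble.} The function $I(t)=\int_{\Omega_t}F$ is nondecreasing, so $\int I'\,dt\le\int_NF$. Let $D_t=\{a':(t,a')\in D\}$. By Fubini's theorem we can fix a $t$ at which $I$ is differentiable and
\begin{equation}\label{slow}
I'(t)<\int_{D_t}\sigma(t,a')|\deg(x,(t,a'))|\,da'.
\end{equation}
Write $h=h_t$, and let $\Sigma$ be the regular part of $\partial\Omega_t$ in the interior of $N$. As $s\downarrow0$ we have $\Omega_{t+s}\to\Omega_t$ in $L^1$. So near each relatively compact open subset of $\Sigma$, the hypersurface $\partial\Omega_{t+s}$ is the normal graph of a function $u_s\ge0$ that tends smoothly to $0$, and
\[(1-o(1))\int Fu_s\le I(t+s)-I(t).\]
Subtracting the two equations \eqref{EL} gives a linear elliptic equation for $u_s/s$ with smoothly converging coefficients. By interior estimates, a subsequence of $u_s/s$ converges locally smoothly to a function $\varphi\ge0$ on $\Sigma$ with
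\begin{gather}
\int_\Sigma F\varphi\le I'(t),\label{coarea}\\
-\Delta_f\varphi-\big(|A|^2+\Ric(\nu,\nu)-\nabla^2f(\nu,\nu)-\nu(h)\big)\varphi=\frac1\chi.\label{jacobi}
\end{gather}
Here $\Delta_f=\Delta_\Sigma+\langle\nabla^\Sigma f,\nabla^\Sigma\,\cdot\,\rangle$. Equation \eqref{jacobi} cannot hold at a zero of $\varphi$, so $\varphi>0$.

By the Gauss equation and \eqref{EL}, the weighted scalar curvature of $(\Sigma,e^f)$ is
\[S-2\Ric(\nu,\nu)+2\nabla^2f(\nu,\nu)-|A|^2+h^2.\]
Multiplying the weight by $\varphi\psi$ adds $-2\Delta_f\varphi/\varphi-2\Delta_f\psi/\psi+|\nabla\log(\varphi/\psi)|^2$. Take $\psi=G^{1/2}$, where $G$ is any positive smooth function on $\Sigma$. Then the weighted scalar curvature $S'$ of $(\Sigma,e^f\varphi G^{1/2})$ satisfies
\begin{equation}\label{gain}
S'\ge S_0-\frac{\Delta_fG}{G}+\frac12|\nabla\log G|^2,\qquad S_0:=S+h^2-2\nu(h)+\frac{2}{\chi\varphi}.
\end{equation}
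Note that
\begin{equation}\label{S0}
\chi^2S_0=\chi^2S+(x_1-t)^2+2(x_1-t)\nu(\chi)-2\chi\nu(x_1)+2\chi/\varphi.
\end{equation}

Suppose that $k=1$. Then $t\in D$, and \eqref{EL} and \eqref{jacobi} say that $S_0=0$. By \eqref{degree}, $\Sigma$ has at least $|\deg(x,t)|$ points. By \eqref{slow} and \eqref{coarea}, $F\varphi<\sigma(t)$ at one of them. At that point \eqref{S0} gives $\chi^2S_0>P>0$, a contradiction.

Now suppose that $k\ge2$, and put $m=k-1$. For $a'\in D_t$ and functions $\Theta,\chi'$ on $\Sigma$, put $r'=|x'-a'|$ and
\[P'(\Theta,\chi')=\chi'^2\Theta+r'^2-2r'|\nabla^\Sigma\chi'|-2\chi'|d(x'|_\Sigma)|_1+2m\chi'\Big(\frac{F\varphi}{\sigma(t,a')}\Big)^{1/m}.\]
We have the elementary inequalities
\begin{gather*}
|x_1-t||\nu(\chi)|+r'|\nabla^\Sigma\chi|\le r|\nabla\chi|,\qquad \nu(x_1)+|d(x'|_\Sigma)|_1\le|dx|_1,\\
1/\varphi+m(F\varphi/\sigma)^{1/m}\ge k(F/\sigma)^{1/k}.
\end{gather*}
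Together with \eqref{S0}, they give
\begin{equation}\label{inherit}
P'(S_0,\chi)\ge P\ge c_0/4.
\end{equation}

\emph{Step 3: The singular set.} Let $\Gamma$ be the compact set of singular points of $\partial\Omega_t$ in $N_1$. Since $x'(\Gamma)$ is a null set, \eqref{slow} remains true with $D_t$ replaced by a compact subset $D'$ disjoint from $x'(\Gamma)$. From now on $a'\in D'$. Then $r'\ge\eta'>0$ on a neighborhood of $\Gamma$, and $r'\ge2\eta$ on $\Sigma\cap\mathcal C$ by \eqref{barrier}.

If $\Gamma$ is empty, take $G=\theta=1$ below. Otherwise $m\ge7$ and $\dim\Gamma\le m-7$. Embed $N$ isometrically in a Euclidean space. By \eqref{EL}, $\Sigma$ has bounded mean curvature there. Let $K$ be large and $\ep$ small. The constants $C$ in this step are independent of both. Cover $\Gamma$ by finitely many open Euclidean balls $B(p_j,\varrho_j)$ with $p_j\in\Gamma$ and $\sum\varrho_j^{m-13/2}\le\ep$. Put
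\[ G=1+\sum_j\varrho_j^{m-13/2}d_j^{-\beta},\qquad d_j=(\varrho_j^2+|\cdot-p_j|^2)^{1/2},\qquad\beta=m-\tfrac52.\]
Since $\Delta_f(d_j^2)\ge2m-Cd_j$ and $|\nabla d_j|\le1$, we have
\[-\Delta_f(d_j^{-\beta})\ge\beta\big(\tfrac12-Cd_j\big)d_j^{-\beta-2}\ge Kd_j^{-\beta}-C_K.\]
Hence $-\Delta_fG\ge K(G-1)-C_K\ep$. By \eqref{gain},
\begin{equation}\label{gain2}
\begin{aligned}
S'&\ge S_0-C_K\ep&&\text{on }\Sigma,\\
S'&\ge\tfrac K2-C-C_K\ep+\tfrac12|\nabla\log G|^2&&\text{where }G\ge2.
\end{aligned}
\end{equation}
For small $\ep$, we have $G\ge c\varrho_j^{-4}>2$ on $B(p_j,2\varrho_j)$. Also $G-1\le\ep\dist(\cdot,\Gamma)^{-\beta}$, so $r'\ge\eta'$ wherever $G\ge2$. Let $\theta_j$ be a cutoff equal to $0$ on $B(p_j,\varrho_j)$ and to $1$ outside $B(p_j,2\varrho_j)$, with $|\nabla\theta_j|\le1/\varrho_j$. Put $\theta=\min_{j\ge1}\theta_j$ and
\[\chi'=\chi\,\theta_0\,\theta\,\min\{1,(2/G)^{1/3}\}.\]
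This is a Lipschitz function with compact support in $\Sigma$. We claim that $P'=P'(S',\chi')$ has a positive lower bound almost everywhere on $\Sigma\cap N_1$. There are three cases.

Where $G<2$ outside $\mathcal C$, we have $\chi'=\chi$. So $P'\ge c_0/4-C_K\ep$ by \eqref{inherit} and \eqref{gain2}.

Where $G<2$ in $\mathcal C$, we have $\chi'=\delta\theta_0$. So \eqref{S0} gives $P'\ge4\eta^2-C_0\delta-C_K\ep$, with $C_0$ independent of $\delta$ and $t$. We may assume that $\delta$ was chosen with $C_0\delta\le\eta^2$.

Where $G\ge2$, we have
\[|\nabla\chi'|\le\chi'\big(C+\tfrac13|\nabla\log G|\big)+\frac{r'}{16}+C\max_j\varrho_j^{1/3}.\]
For small $\ep$, it follows that $r'^2-2r'|\nabla\chi'|\ge\frac14\eta'^2-\chi'^2(C+\frac12|\nabla\log G|^2)$. So by \eqref{gain2},
\[P'\ge\big(\tfrac K2-C-C_K\ep\big)\chi'^2-C\chi'+\tfrac14\eta'^2.\]

Choosing first $K$ large and then $\ep$ small proves the claim. The compact set $\partial\Omega_t\cap N_1\cap x'^{-1}(D')$ misses $\Gamma$ and $\mathcal C$. Choose a smooth compact domain $N'\subset\Sigma\cap N_1$ whose interior contains this set and the support of $\chi'$. By \eqref{degree}, $|\deg(x'|_{N'},a')|=|\deg(x,(t,a'))|$ for $a'\in D'$. The inductive hypothesis and \eqref{coarea} now give
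\[\int_{D'}\sigma(t,a')|\deg(x,(t,a'))|\,da'\le\int_{N'}F\varphi\le I'(t),\]
contradicting the choice of $D'$.
\end{proof}

\begin{lem}\label{spectral}
Let $M^n$ be an oriented smooth Riemannian manifold. Let $x:M\to\rr^n$ and $\zeta\ge0$ be Lipschitz, with $U=\{\zeta>0\}$ relatively compact and $R\ge\kappa$ on $U$. Let $W\in L^n(U)$ satisfy $\int4|\nabla u|^2+Wu^2\ge0$ for all $u\in C_c^\infty(U)$. Then, for every bounded continuous $\sigma\ge0$,
\[\int\sigma\,d\|x_\#(T\res U)\|\le\int_UJ_\sigma\big(x,\zeta,|\nabla\zeta|,|dx|_1+\tfrac12\zeta^2(W-\kappa)\big).\]
\end{lem}

\begin{proof}
Choose smooth $x_j,\zeta_j$ that converge uniformly to $x,\zeta$, with bounded gradients converging almost everywhere. After subtracting small constants from $\zeta_j$, we may assume that $0$ is a regular value and that $N_j=\{\zeta_j\ge0\}$ is a compact subset of $U$. The first Dirichlet eigenvalue of $-4\Delta+W$ depends continuously on $W\in L^n$. So on a slightly larger domain we can find a smooth $W_j$, within $1/j$ of $W$ in $L^n$, for which this eigenvalue is nonnegative. Let $u_j>0$ be a first eigenfunction on each component, and put $f=2\log u_j$. Then $S=R-4\Delta u_j/u_j\ge\kappa-W_j$ on $N_j$.

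Put $\chi=\zeta_j^2$ and
\[b=|dx_j|_1+\tfrac12\zeta_j^2(W_j-\kappa),\qquad F=J_\sigma(x_j,\zeta_j,|\nabla\zeta_j|,b)+1/j.\]
Let $D$ be a compact subset of $\{\sigma>0\}\smallsetminus x_j(\partial N_j)$, and let $a\in D$. On $\partial N_j$ we have $P=r^2>0$. At an interior point, write $a=x_j+\zeta_j\xi$. Then
\[P\ge2\zeta_j^2\Big(n(F/\sigma(a))^{1/n}-\big(b+2|\nabla\zeta_j||\xi|-\tfrac12|\xi|^2\big)\Big)>0.\]
By compactness, Proposition \ref{descent} applies. Since $x_j(\partial N_j)$ is a null set, we conclude that $\int\sigma\,d\|x_{j\#}(T\res N_j)\|\le\int_{N_j}F$. Now let $j\to\infty$. The currents $x_{j\#}(T\res N_j)$ converge weakly to $x_\#(T\res U)$, and mass is lower semicontinuous. The right sides converge by \eqref{Jlip} and dominated convergence.
\end{proof}

If $(y,q)$ is admissible, then taking $\rho=u^2$ in \eqref{admissible} gives
\begin{equation}\label{tospectral}
\int qu^2\le\int2y|u||\nabla u|\le\int\tfrac12y^2u^2+2|\nabla u|^2.
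\end{equation}
So Lemma \ref{spectral} applies with $W=y^2-2q$, and \eqref{Sc} follows.

\section{Proof of Theorem \ref{limits}}\label{sec-limits}

We regard all of the spaces as subsets of $Z$, and we write $n'=n/(n-1)$. The plan is to extend the test functions from $X$ to $Z$ and restrict them to $X_j$. The restricted pair $(y,q)$ need not be admissible, because $X_j$ may contain small regions that are almost cut off from the rest. We will see that admissibility can be restored by changing $q$ slightly in $L^n$, which is harmless by \eqref{Jlip}.

\begin{lem}\label{extend}
Let $x:X\to\rr^k$ be Lipschitz, let $U\subset X$ be bounded and open, and let $0<\ep<1$. Then $x$ has a Lipschitz extension $\tilde x$ to $Z$ such that $|D\tilde x|\le C$ at every point of $X$, with $C$ independent of $\ep$, and $|D\tilde x|\le|Dx|+\ep$ on $U$ outside a set of $\mu$-measure at most $\ep$.
\end{lem}

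\begin{proof}
Partition $U$ into Borel sets on which $|Dx|$ varies by less than $\ep/2$. By separability and inner regularity, there are finitely many disjoint compact sets $K_i$, covering all but $\ep$ of the measure of $U$, with the following property. On some neighborhood $V_i$ of $K_i$ in $X$ we have $x=\sum f_\alpha w_\alpha$, where $\sum|w_\alpha|\Lip(f_\alpha)\le\inf_{K_i}|Dx|+\ep$. Extending each $f_\alpha$ with the same Lipschitz constant gives a map $x^i:Z\to\rr^k$.

Let $x^0$ be a fixed Lipschitz extension of $x$. Choose Lipschitz cutoffs $\theta_i$, equal to $1$ near $K_i$, with disjoint bounded supports that meet $X$ only within $V_i$. Put $\tilde x=x^0+\sum\theta_i(x^i-x^0)$. At a point $p\in X$ in the support of $\theta_i$, both factors of $(\theta_i-\theta_i(p))(x^i-x^0)$ vanish. Therefore $|D\tilde x|\le(1-\theta_i)|Dx^0|+\theta_i|Dx^i|$ at $p$, and the result follows.
\end{proof}

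If $O\subset Z$ is bounded and open with $\mu(\partial O)=0$, then $\mu_j\res O\to\mu\res O$ and $T_j\res O\to T\res O$ weakly. The next lemma is where the convergence of volumes is most important.

\begin{lem}\label{compact}
With $O$ as above, let $\rho_j\ge0$ vanish outside $O$, and suppose that $\|\rho_j\|_{L^{n'}(\mu_j)}\le1$ and $\Per_1(\rho_j)\le C$. Then there is a $\rho\ge0$, vanishing outside $O$, with $\|\rho\|_{L^{n'}(\mu)}\le1$, such that $\rho_j\mu_j\to\rho\mu$ and $T_j\res\rho_j\to T\res\rho$ weakly along a subsequence.
\end{lem}

\begin{proof}
By H\"older's inequality the measures $\rho_j\mu_j$ are tight. By duality, a subsequence converges to $\rho\mu$ with $\rho$ as stated. Let $S_j=T_j\res\rho_j$, and let $S$ be the pointwise limit of the functionals $S_j$ along any free ultrafilter. It suffices to prove that $S=T\res\rho$.

We first show that $S$ is a current. It is multilinear and local, and its mass is bounded by $\rho\mu$. It remains to check continuity. The product rule \cite[Theorem 3.5]{AK} gives
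\[S_j(f,u,\pi_2,\ldots,\pi_n)=\partial S_j(fu,\pi_2,\ldots,\pi_n)-S_j(u,f,\pi_2,\ldots,\pi_n).\]
Hence $|S(f,\pi)-S(f,\pi')|\le C\sup|\pi-\pi'|$, where $C$ depends on $f$ and on the Lipschitz constants. Now let $\pi^i\to\pi$ pointwise with bounded Lipschitz constants, and let $K$ be compact. By truncating $\pi^i-\pi$, we obtain maps $\tilde\pi^i$ that converge uniformly to $\pi$ and agree with $\pi^i$ on a neighborhood of $K$. By locality, $|S(f,\pi^i)-S(f,\tilde\pi^i)|\le C\int_{Z\smallsetminus K}\rho\,d\mu$. The right side can be made arbitrarily small, so $S(f,\pi^i)\to S(f,\pi)$.

Thus $S$ is an $n$-current with $\|S\|\le\rho\mu$. Working in bi-Lipschitz charts for $T$ \cite[Theorems 3.8 and 4.5]{AK}, we see that $S=T\res\rho'$ with $|\rho'|\le\rho$. Let $\eta>0$. By \cite[Proposition 2.7]{AK} there is a finite sum $\omega=\sum(f_\alpha,\pi^\alpha)$, with $\sum|f_\alpha|\le1$ and $\Lip(\pi^\alpha_i)\le1$, such that $(T\res O)(\omega)>\mu(O)-\eta$. Define $\tau_j$ by $(T_j\res E)(\omega)=\int_E\tau_j\,d\mu_j$ for Borel sets $E\subset O$, and define $\tau$ similarly. These functions take values in $[-1,1]$, and
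\[\int_O(1-\tau_j)\,d\mu_j\to\int_O(1-\tau)\,d\mu<\eta.\]
By H\"older's inequality,
\[\int\rho'\,d\mu+2\eta^{1/n}\ge\int\rho'\tau\,d\mu=S(\omega)=\lim\int\rho_j\tau_j\,d\mu_j\ge\int\rho\,d\mu-2\eta^{1/n}.\]
Since $\eta$ is arbitrary, $\rho'=\rho$.
\end{proof}

Now let $x,\zeta,y,q,\sigma$ be as in \eqref{Sc} on $X$. Fix a small $\ep>0$ with $\mu(\zeta=\ep)=0$. Extend $x$ and $\zeta$ to $Z$ by Lemma \ref{extend}, keeping the same names. After taking its positive part and cutting it off far away, we may assume that $\zeta\ge0$ has bounded support. Extend $y$ to a bounded nonnegative Lipschitz function. Choose a bounded continuous $\tilde q$ on $Z$ with $\|\tilde q-q\|_{L^n(U)}<\ep$, and put $O=\{\zeta>\ep\}\subset Z$.

We claim that for large $j$, every $\rho\ge0$ in $L^{n'}(\mu_j)$ that vanishes outside $O$ satisfies
\begin{equation}\label{almost}
\int\tilde q\rho\,d\mu_j-\Per_{y+\ep}(\rho)\le2\ep\|\rho\|_{L^{n'}(\mu_j)}.
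\end{equation}
Otherwise, along a subsequence there are counterexamples $\rho_j$ of norm $1$. They satisfy $\ep\Per_1(\rho_j)\le\Per_{y+\ep}(\rho_j)\le C$, so Lemma \ref{compact} provides a limit $\rho$. Lipschitz functions on $X$ with $\sum|f_\alpha|\le y$ extend to Lipschitz functions on $Z$ with $\sum|f_\alpha|\le y+\ep$, by cutting off near $X$. Hence $\Per_y(\rho)\le\liminf\Per_{y+\ep}(\rho_j)$, and
\[\int\tilde q\rho\,d\mu\ge\Per_y(\rho)+2\ep\ge\int q\rho\,d\mu+2\ep.\]
This contradicts the choice of $\tilde q$ and proves the claim.

On the convex cone where it is finite, the left side of \eqref{almost} is a concave homogeneous function of $\rho$. By the Hahn--Banach theorem, it is bounded above by $\int\beta_j\rho\,d\mu_j$ for some $\beta_j$ with $\|\beta_j\|_{L^n(\mu_j)}\le2\ep$. In other words, $(y+\ep,\tilde q-\beta_j)$ is admissible on $O\cap X_j$.

We apply \eqref{Sc} on $X_j$ to this pair, to $x$, and to $(\zeta-\ep)_+$. Computing $|Dx|$ and $|D\zeta|$ on $Z$ instead of $X_j$ only increases them. So by \eqref{Jlip}, for large $j$,
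\begin{gather*}
\int\sigma\,d\|x_\#(T_j\res O)\|\le\int_OJ_\sigma(x,\zeta-\ep,|D\zeta|,b)\,d\mu_j+C\ep,\\
b=|Dx|+\tfrac12(\zeta-\ep)^2\big((y+\ep)^2-2\tilde q-\kappa\big).
\end{gather*}
Here $C$ is independent of $\ep$. Indeed, $|Dx|+|D\zeta|^2+|\tilde q|$ is bounded and upper semicontinuous on $Z$, so the limit superior of its norm in $L^n(\mu_j\res O)$ is at most its norm in $L^n(\mu\res O)$. The integrand on the right is also bounded and upper semicontinuous, while the left side is lower semicontinuous under weak convergence. The same inequality therefore holds with $T$ and $\mu$ in place of $T_j$ and $\mu_j$. Letting $\ep\to0$ and using Lemma \ref{extend} and \eqref{Jlip}, we obtain \eqref{Sc} on $X$. \qed

\section{Proof of Theorem \ref{pmt}}\label{sec-pmt}

In Euclidean space, \eqref{Sc} becomes an equality for a Gaussian test configuration. Its first variation at that configuration is a Gaussian average of the linearized scalar curvature. A very wide Gaussian therefore detects the mass. The rest of the space will be mapped to a point, where it contributes nothing.

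Let $\theta$ be a smooth radial cutoff that equals $1$ on $B_1$ and is positive exactly on $B_2$. For a continuous metric $g=\delta+h$ in coordinates $z$ and a large number $\Lambda$, put $\gamma(z)=(2\pi)^{-n/2}e^{-|z|^2/2}$ and
\begin{equation}\label{gauss}
x=z,\qquad\zeta=\frac{\theta(z/\Lambda)}{\sqrt2},\qquad Y=\frac{z_i\partial_i}{\sqrt{\det g}},\qquad\sigma(a)=\Big(\frac2\pi\Big)^{n/2}e^{-2|a|^2}.
\end{equation}
Both $\gamma$ and $\sigma$ have integral $1$. Let $J$ be the corresponding integrand in \eqref{Sc}, with $y=|Y|$ and $q=\Div Y=n/\sqrt{\det g}$.

\begin{lem}\label{gaussian}
There are constants $\ep_0,\Lambda_0,C$, depending only on $n$, such that if $|h|\le\ep_0$, $|\kappa|\le1$, and $\Lambda\ge\Lambda_0$, then
\[J\sqrt{\det g}\le e^{-\kappa/2}\Big(\gamma+\tfrac12\big(h_{ij}\partial_i\partial_j\gamma-h_{ii}\Delta\gamma\big)+C|h|^2e^{-|z|^2/4}\Big)\quad\text{on }B_\Lambda,\]
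and $J\sqrt{\det g}\le Ce^{-|z|^2/9}$ on $B_{2\Lambda}\smallsetminus B_\Lambda$.
\end{lem}

\begin{proof}
On $B_\Lambda$ we have $|D\zeta|=0$, and the last argument of $J_\sigma$ is $b=\tr g^{-1/2}+\frac14(y^2-2q-\kappa)$. Put $a=z+\xi/\sqrt2$. The inequalities $[s/n]_+^n\le2^{-n}e^{2s-n}$ and $2|a|^2+2|a-z|^2\ge|z|^2$ give
\[J\le(2\pi)^{-n/2}\exp(2b-n-|z|^2).\]
Thus $J\sqrt{\det g}\le\gamma e^{\Theta-\kappa/2}$, where
\begin{align*}
\Theta&=2(\tr g^{-1/2}-n)+\frac12\Big(\frac{g(z,z)}{\det g}-|z|^2\Big)-\Big(\frac{n}{\sqrt{\det g}}-n\Big)+\frac12\log\det g\\
&=\tfrac12\big(h(z,z)-\tr h-(|z|^2-n)\tr h\big)+O\big(|h|^2(1+|z|^2)\big).
\end{align*}
The first assertion follows from $e^\Theta\le1+\Theta+\Theta^2e^{|\Theta|}$.

On the annulus, the bracket in the definition of $J_\sigma$ is at most $C|z|^2$, and it is positive only if $|\xi|\le\zeta y+C$. In that case $\zeta|\xi|\le\frac34|z|$, so $\sigma(z+\zeta\xi)\le Ce^{-|z|^2/8}$. This gives the second assertion.
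\end{proof}

Let $E$ be an asymptotically flat end, with $\tau<n/2$ without loss of generality. Extend $h$ to a $C^2$ tensor on $\rr^n$, and choose $r_0\ge2$ so that $|h|\le\ep_0$ outside $B_{r_0}$. Shrink $X$ and the coordinates by a large factor $L$. The metric on the end becomes $\delta+h_L$, where $h_L(z)=h(Lz)$. Put $s=r_0/L$.

We modify \eqref{gauss} as follows. Multiply $x$ and $Y$ by $1-\theta(z/s)$, cut them off outside $B_{3\Lambda}$, and extend them by zero to the rest of $X$. Replace $\sigma$ by a continuous function $\sigma'$, with $0\le\sigma'\le\sigma$, that vanishes near the origin. Extend $\zeta$ by $1/\sqrt2$ to $X\smallsetminus E$. Then multiply it by a cutoff that has bounded support and a very small Lipschitz constant, and that equals $1$ near $E\cap\{|z|\le2\Lambda\}$.

With these choices, $x_\#(T\res U)$ is integration over $B_{2\Lambda}$. Outside $E\cap\{|z|\ge s\}$, the functions $x$, $|Dx|$, $y$, and $q$ all vanish. There the bracket in $J_{\sigma'}$ is positive only if $|\xi|<4|D\zeta|$, in which case $\sigma'(\zeta\xi)=0$. So this region contributes nothing to \eqref{Sc}. On $\{s\le|z|\le2s\}$ the integrand is bounded, so that region contributes $O(L^{-n})$. Everywhere else we use Lemma \ref{gaussian} with $\kappa=0$. Letting $\sigma'\uparrow\sigma$ and then $\Lambda\to\infty$, we obtain
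\[0\le\int_{\rr^n}\big((h_L)_{ij}\partial_i\partial_j\gamma-(h_L)_{ii}\Delta\gamma\big)+C\int_{\rr^n}|h_L|^2e^{-|z|^2/4}+CL^{-n}.\]
The second integral is $O(L^{-2\tau})$. We integrate by parts in the first, undo the scaling, and multiply by $L^{n-2}$ to get
\[\int_{\rr^n}(\partial_i\partial_jh_{ij}-\Delta h_{ii})\,\gamma(z/L)\,dz\ge-CL^{n-2-2\tau}-CL^{-2}.\]
The function $\gamma(z/L)/\gamma(0)$ is an average of indicator functions of balls. By the divergence theorem, the left side therefore tends to $2(n-1)|S^{n-1}|\gamma(0)\,m$ as $L\to\infty$. The right side tends to zero, so $m\ge0$. \qed

\section{Proof of Theorem \ref{holder}}\label{sec-holder}

Clearly (a) implies (b). The main task is to show that (b) implies (c). Once $g$ is known to be $W^{1,2}$, narrow Gaussians recover the distributional inequality, and the sign of the quadratic error in Lemma \ref{gaussian} does not matter. To prove that $g$ is $W^{1,2}$, we use a better test configuration. In harmonic coordinates its quadratic term has a favorable sign after averaging over translations.

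\begin{lem}\label{todistr}
If a $C^0\cap W^{1,2}_{\mathrm{loc}}$ metric satisfies $\Sc\ge\kappa$ near each point, then its distributional scalar curvature is at least $\kappa$.
\end{lem}

\begin{proof}
Work in a small chart, with coordinates $w$, in which $\frac14\delta<g<4\delta$. Let $\psi\ge0$ be a test function. We may extend $g$ from a neighborhood of its support so that $g=\delta$ outside a compact set. For $p$ in the support of $\psi$ and small $\ell>0$, apply \eqref{Sc} and Lemma \ref{gaussian} to $\ell^{-2}g$, with $z=g(p)^{1/2}(w-p)/\ell$ and $\Lambda=\ell^{-1/2}$. Write $\gamma(z)\,dz=\gamma_{p,\ell}(w)\,dw$. Let $V_p$ be the vector field in \eqref{distr} with $g^{-1}$ frozen at $p$. After an integration by parts we get, uniformly in $p$,
\[\kappa\le-\int V_p^k\partial_k\gamma_{p,\ell}\,dw+C\int\frac{|g(p+\ell v)-g(p)|^2}{\ell^2}e^{-c|v|^2}dv+o(1).\]
Since $|V-V_p|\le C|g-g(p)||\partial g|$, we may replace $V_p$ by $V$ if we increase $C$ and add $C\int|\partial g(p+\ell v)|^2e^{-c|v|^2}dv$ to the right side. Now multiply by $\psi(p)$ and integrate in $p$:
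\[\kappa\int\psi\le-\int V^k\partial_k\psi_\ell+C\int\psi|\partial g|^2+o(1),\qquad\psi_\ell(w)=\int\psi(p)\gamma_{p,\ell}(w)\,dp.\]
We have $\psi_\ell(w)=\int\Phi_v(w-\ell v)\,dv$, where $\Phi_v=\psi\sqrt{\det g}\,\gamma(g^{1/2}v)$. These functions satisfy $\int\Phi_v\,dv=\psi$ and $\|\Phi_v\|_{W^{1,2}}\le Ce^{-c|v|^2}$. So $\psi_\ell\to\psi$ in $W^{1,2}$, and we conclude that
\[R_g\ge\kappa-C|\partial g|^2\]
as distributions, with $C$ depending only on $n$.

It follows that $R_g$ is a signed measure whose singular part is nonnegative. The density of its absolutely continuous part does not depend on the chart, and in each chart as above it is at least $\kappa-C|\partial g|^2$ almost everywhere. Apply this to the countably many changes of coordinates given by quadratic polynomials with rational coefficients. At almost every point, these make $|g-\delta|$ and $|\partial g|$ as small as we like. Hence the density is at least $\kappa$.
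\end{proof}

\begin{prop}\label{regularity}
There are constants $\ep_1$ and $C$, depending only on $n$ and $\alpha$, with the following property. Let $0<\ep\le\ep_1$ and $\Lambda=\ep^{-1/2}$. Let $g$ be a $C^{0,\alpha}$ metric on $B_{5\Lambda}\subset\rr^n$ for which the coordinate functions are harmonic, $|g-\delta|\le\ep$, and $\Sc\ge-\ep$. Then $g\in W^{1,2}(B_{1/2})$ and $\int_{B_{1/2}}|\partial g|^2\le C\ep$.
\end{prop}

\begin{proof}
Extend $g$ to $\rr^n$ with $|g-\delta|\le\ep$. Denote the coordinates by $w$, and write $G=g^{-1}$ and $\phi=\sqrt{\det g}$. The harmonic coordinate condition says that $\partial_j(\phi G^{ij})=0$ on $B_{5\Lambda}$. Throughout the proof, $p\in B_1$, $G_p=G(p)$, and $\ell>0$ is small, depending on $\ep$.

\emph{Step 1: An eigenvalue bound.} Put $x=G_p^{1/2}(w-p)/\ell^2$. We claim that the first Dirichlet eigenvalue $\lambda$ of
\[-4\Delta_g+|x|^2-2|dx|_1\]
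on $B_{4\Lambda}$ is at most $C\ep$. Let $u>0$ be the eigenfunction, which is $C^1$ by Schauder theory. The vector field $Y=-2\nabla u/u$ satisfies
\[|Y|^2-2\Div Y=|x|^2-2|dx|_1-\lambda.\]
Let $\zeta=\theta(w/\Lambda)$, with $\theta$ as in Section \ref{sec-pmt}, so that $|\nabla\zeta|^2\le C\ep(1-\zeta)$. Apply \eqref{Sc} with nonzero functions $\sigma$ supported closer and closer to the origin. The left side is always positive, so the bracket in $J_\sigma$ is positive at some point and some $\xi$ with $\sigma(x+\zeta\xi)>0$. These vectors $\xi$ are bounded. In the limit we find a point and a vector $\xi$ with $x=-\zeta\xi$ and
\[\zeta^2(\lambda-\ep)\le2(1-\zeta^2)|dx|_1-(1-\zeta^4)|\xi|^2+4|\nabla\zeta||\xi|.\]
Since $x$ vanishes only at $p$, we have $\zeta>0$ at this point. If $\zeta=1$, then $\lambda\le\ep$. Otherwise $|\xi|^2\ge|x|^2\ge c\ell^{-4}$, while $|dx|_1\le C\ell^{-2}$. So the right side is at most $4|\nabla\zeta||\xi|-\frac12(1-\zeta)|\xi|^2$. This is negative if $\zeta\le\frac12$, and it is always at most $C\ep$. The claim follows.

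\emph{Step 2: Expansion to second order.} Write $w=p+\ell v$, and put
\[H_p(v)=G(p+\ell v)-G_p,\qquad e(p)=\int|H_p|^2e^{-|v|^2/4}dv,\]
and $\phi_\ell(p)=\int\phi(p+\ell v)\gamma(v)\,dv$. Let $\mathcal N=-\Delta+v\cdot\partial$ be the Ornstein--Uhlenbeck operator on $L^2(\gamma)$. For a function $P$ with $\gamma$-mean $\bar P$, put $\|P\|_{-1}=\|\mathcal N^{-1/2}(P-\bar P)\|_{L^2(\gamma)}$. For a field of symmetric matrices $H(v)$, put
\[Q(H)=\int|H|^2\gamma\,dv-\|\tr H-H(v,v)\|_{-1}^2.\]
This quadratic form is bounded on $L^2(e^{-|v|^2/4}dv)$. We claim that
\begin{equation}\label{second}
\ell^2G^{ij}\partial_i\partial_j\phi_\ell(p)+\tfrac14Q(H_p)\le C\ep\ell^2+C\ep\,e(p).
\end{equation}

Use the coordinates $v$ and the metric $\ell^{-2}g$. Because the coordinates are harmonic, the Laplacian of $|v|^2/2$ is $\tr G$. Writing $u=\gamma^{1/2}\omega$, we therefore obtain from Step 1 that
\begin{equation}\label{ground}
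\int\big(4G(\partial\omega,\partial\omega)+P'\omega^2\big)\phi\gamma\,dv\le0,\qquad P'=P-C\ep\ell^2,
\end{equation}
where
\[P=\tr H_p-H_p(v,v)+\Big[\tr G+\tr G_p-2\tr\big(G_p^{1/2}GG_p^{1/2}\big)^{1/2}\Big].\]
The bracket is a smooth function of $(G_p,G)$ that vanishes to second order on the diagonal. When $G_p=I$ it equals $|G^{1/2}-I|^2$. Hence it is $(\frac14+O(\ep))|H_p|^2$.

Write $\omega=\bar\omega+\omega_0$, where $\bar\omega$ is the $\gamma$-mean. We have $|P'|\le C\ep(1+|v|^2)$ and $\int(1+|v|^2)\omega_0^2\gamma\le C\|\partial\omega_0\|^2$, the norm being that of $L^2(\gamma)$. So \eqref{ground} gives
\[(4-C\ep)\|\partial\omega_0\|^2-2|\bar\omega|\,\|P'\phi\|_{-1}\|\partial\omega_0\|+\bar\omega^2\int P'\phi\gamma\le0.\]
It follows that $\bar\omega\neq0$ and that
\begin{align*}
\int P'\phi\gamma&\le\big(\tfrac14+C\ep\big)\|P'\phi\|^2_{-1}\\
&\le\tfrac14\|\tr H_p-H_p(v,v)\|_{-1}^2+C\ep\,e(p)+C\ep\ell^2.
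\end{align*}
Finally,
\[\int\big(\tr H_p-H_p(v,v)\big)\phi\gamma\,dv=\int\phi\,(G_p^{ij}-G^{ij})\,\partial_i\partial_j\gamma\,dv.\]
The term containing $G_p^{ij}$ is $\ell^2G^{ij}\partial_i\partial_j\phi_\ell(p)$. The term containing $G^{ij}$ is exponentially small in $1/\ell$, because $\phi G$ is divergence free on $B_{5\Lambda}$. This proves \eqref{second}.

\emph{Step 3: The sign of $Q$.} Extend $Q$ to a Hermitian form. Let $k\neq0$, and let $B$ be a complex symmetric matrix with $Bk=0$ and $\tr B=0$. The polynomial $B(v,v)$ does not depend on $t=v\cdot k/|k|$. It is an eigenfunction of $\mathcal N$ with eigenvalue $2$ and squared norm $2|B|^2$. Let $c_j$ be the coefficients of $e^{i|k|t}-1$ in the orthonormal basis of Hermite polynomials in $t$. Then
\[Q\big(B(e^{ik\cdot v}-1)\big)=|B|^2\sum_{j\ge0}\Big(1-\frac2{j+2}\Big)|c_j|^2\ge\tfrac13|B|^2\big(1-e^{-|k|^2}\big).\]
An arbitrary symmetric matrix $B$ differs from one of this kind by at most $C(|Bk|/|k|+|\tr B|)$. Since $Q$ is bounded, we obtain for every $B$
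\begin{equation}\label{symbol}
Q\big(B(e^{ik\cdot v}-1)\big)\ge\min\{1,|k|^2\}\Big(c|B|^2-C\frac{|Bk|^2}{|k|^2}-C|\tr B|^2\Big).
\end{equation}

For a compactly supported function or matrix field $A$ on $\rr^n$, put $A_p(v)=A(p+\ell v)-A(p)$ for every $p\in\rr^n$, and put
\[\mathcal E(A)=\ell^{-2}\iint|A_p(v)|^2e^{-|v|^2/4}\,dv\,dp.\]
By Plancherel's theorem, $\mathcal E(A)$ is comparable to $\int\min\{|k|^2,\ell^{-2}\}|\hat A|^2dk$. Fix a cutoff $\eta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and set
\[A=\eta(G-I),\qquad a=\eta(\phi-1),\qquad A'=\eta(\phi G-I).\]
Then $|A_p(v)-\eta(p)H_p(v)|\le C\ep|\eta(p+\ell v)-\eta(p)|$. The divergence of $A'$ is $(\phi G-I)\partial\eta$, so $\int|\hat A'k|^2dk\le C\ep^2$. Each of $A'-A-aI$ and $\tr A+2a$ is $\eta$ times a smooth function of $G$ that vanishes to second order at $I$. So $\mathcal E$ of each of them is at most $C\ep^2(\mathcal E(A)+1)$. By Plancherel's theorem and \eqref{symbol}, it follows that for small $\ep$,
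\begin{equation}\label{average}
\begin{gathered}
\ell^{-2}\int\eta^2Q(H_p)\,dp\ge c\,\mathcal E(A)-C\mathcal E(a)-C\ep,\\
\ell^{-2}\int\eta^2e(p)\,dp\le2\mathcal E(A)+C\ep^2.
\end{gathered}
\end{equation}

\emph{Step 4: Conclusion.} Let $\tau>0$ be small, and put $\psi=1-\frac\tau\ep(\phi_\ell-1)$, so that $|\psi\phi-1|\le C(\tau+\ep)$. Since $\phi G$ is divergence free, integration by parts gives
\[\int\eta^2\psi\phi\,G^{ij}\partial_i\partial_j\phi_\ell\ge\frac{\tau}{2\ep}\int\eta^2|\partial\phi_\ell|^2-\frac{C\ep}\tau.\]
Define $a_\ell$ in the same way as $\phi_\ell$. Then $\|\partial a_\ell-\eta\,\partial\phi_\ell\|_{L^2}\le C\ep$. Multiply \eqref{second} by $\ell^{-2}\eta^2\psi\phi$, integrate in $p$, and use \eqref{average}. We get
\[\frac{\tau}{4\ep}\int|\partial a_\ell|^2+c\,\mathcal E(A)\le C\mathcal E(a)+C(\tau+\ep)\mathcal E(A)+\frac{C\ep}\tau.\]
Fix $\tau$, depending only on $n$, so that the middle term on the right is absorbed when $\ep$ is small. Then
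\begin{equation}\label{final}
\ep^{-1}\int|\partial a_\ell|^2+\mathcal E(A)\le C\mathcal E(a)+C\ep.
\end{equation}

Put $s=\ell^2$ and $M(s)=\int(1-e^{-s|k|^2})|\hat a|^2dk$. Then $M'(s)=\int|\partial a_\ell|^2$, and $\mathcal E(a)$ is comparable to $M(s)/s$. So for all small $s$,
\[M'(s)\le C_1\ep\,M(s)/s+C_1\ep^2.\]
Since $a$ is $C^{0,\alpha}$, we have $M(s)=O(s^\alpha)$. If $C_1\ep\le\alpha/2$, we may therefore integrate the derivative of $s^{-C_1\ep}M(s)$ from $0$, which gives $M(s)\le C\ep^2s$. Now \eqref{final} shows that $\mathcal E(A)\le C\ep$ for all small $\ell$. Letting $\ell\to0$ yields $\int|k|^2|\hat A|^2dk\le C\ep$, and the result follows.
\end{proof}

\begin{proof}[Proof that \textup{(b)} implies \textup{(c)}]
A $C^{0,\alpha}$ metric has harmonic coordinates near each point, and they are $C^{1,\alpha}$ (see \cite{Taylor}). In such a chart $g$ is again $C^{0,\alpha}$. Normalize $g$ to be $\delta$ at a given point by a linear change of coordinates, and magnify by $1/r$. For small $r$, Proposition \ref{regularity} applies with $\ep=Cr^{\alpha/2}$. Thus $g$ is a Morrey metric in the chart, with $\beta=\alpha/2$. By Lemma \ref{todistr}, $R_g\ge\kappa$ there.

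Let $\mathcal W$ be the class of $C^1\cap W^{2,2}_{\mathrm{loc}}$ maps whose second derivatives satisfy the same Morrey bound. Transition maps between harmonic charts belong to $\mathcal W$. Indeed, their components have bounded gradients and solve a divergence form equation with $W^{1,2}$ coefficients, so they are $W^{2,2}_{\mathrm{loc}}$ by the method of difference quotients. The transformation law for Christoffel symbols then gives the Morrey bound.

Let $\iota$ be a smooth proper embedding of $M$ in a Euclidean space, and let $\pi$ be the nearest point projection onto $M$. Using a partition of unity and mollification in harmonic charts, approximate $\iota$ in the strong $C^1$ topology by a map $\iota'$ that belongs to $\mathcal W$ in each harmonic chart. Then $\Psi=\pi\circ\iota'$ is a $C^1$ diffeomorphism of $M$. It belongs to $\mathcal W$ as a map from harmonic charts to smooth charts, and so does its inverse in the opposite direction. Hence $\Psi_*g$ is a Morrey metric with $R\ge\kappa$. If $g$ was a Morrey metric to begin with, we apply Lemma \ref{todistr} directly instead.
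\end{proof}

\begin{proof}[Proof that \textup{(c)} implies \textup{(d)}]
Since $\Psi$ can be approximated in $C^1$ by smooth maps, we may assume that it is the identity. We mollify and make a conformal correction, as in \cite{Miao,Lee,JSZ,Hafemann}. Let $\Omega$ be a smooth compact domain containing the given open set. Near $\Omega$ put $g_\ep=\sum\psi_kg_\ep^k$, where $\psi_k$ is a finite partition of unity and $g^k_\ep$ is the convolution of $g$ with a standard mollifier $\varphi_\ep$ in the $k$-th chart. Let $R^k_\ep\ge\kappa$ be the convolution of the distribution $R_g$ in the same chart. Let $m_\ep(p)$ be one plus the average of $|\partial g|^2$ over $B_{C\ep}(p)$.

We claim that $R_{g_\ep}-\sum\psi_kR^k_\ep$ is bounded by $Cm_\ep$ and tends to zero almost everywhere. By the Poincar\'e inequality, the quantities
\[\partial g^k_\ep(p),\qquad\ep\,\partial\partial g_\ep^k(p),\qquad\ep^{-1}(g^k_\ep-g^l_\ep)(p),\]
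and the $L^2$ averages over $B_\ep(p)$ of $\partial g$ and $\ep^{-1}(g-g^k_\ep(p))$, are all at most $Cm_\ep(p)^{1/2}$. Write $V=\mathcal A(g)\partial g$ in \eqref{distr}. The only terms in the difference that are not obviously $O(m_\ep)$ have the form
\[\big(\mathcal A(g_\ep)-\mathcal A(g_\ep^k)\big)\partial\partial g^k_\ep\quad\text{or}\quad\int\big(\mathcal A(g^k_\ep(p))-\mathcal A(g(w))\big)\partial g(w)\,\partial\varphi_\ep(p-w)\,dw,\]
and these are $O(m_\ep)$ by the bounds just listed. At an $L^2$ Lebesgue point $p$ of $\partial g$, replacing $g$ by its first order Taylor polynomial changes each listed quantity by $o(1)$, and hence changes the difference by $o(1)$. For a smooth metric the difference tends to zero. This proves the claim.

Since $m_\ep$ converges in $L^1$, we can choose smooth functions $0\le e_\ep\le Cm_\ep$ with $R_{g_\ep}\ge\kappa-e_\ep$ and $e_\ep\to0$ in $L^1(\Omega)$. We may assume that $\beta\le1$. The Morrey bound survives averaging, so $\int_{B_r}e_\ep\le Cr^{n-2+\beta}$ uniformly in $\ep$. Solve
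\[-\tfrac{4(n-1)}{n-2}\Delta_{g_\ep}v+v=2e_\ep\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega.\]
The metrics $g_\ep$ are uniformly equivalent, so the Green's function is at most $C\dist^{2-n}$ with $C$ independent of $\ep$. Hence
\[0\le v\le Cr^\beta+Cr^{2-n}\|e_\ep\|_{L^1}\]
for every small $r$, and $v\to0$ uniformly as $\ep\to0$. The metrics $(1+v)^{4/(n-2)}g_\ep$ converge uniformly to $g$, and their scalar curvature is
\[(1+v)^{-\frac{n+2}{n-2}}\big(2e_\ep-v+R_{g_\ep}(1+v)\big)\ge\kappa-o(1).\qedhere\]
\end{proof}

\begin{proof}[Proof that \textup{(d)} implies \textup{(a)}]
Let $x,\zeta,y,q,\sigma$ be as in \eqref{Sc}. By completeness, $U$ is relatively compact. Choose $g_j$ as in (d) on a neighborhood of $\overline U$, with volume measures $\mu_j$. The inequalities \eqref{tospectral} hold for $g$. They therefore hold for $g_j$, with $q_j=q\,d\mu/d\mu_j$ and $y_j=(1+o(1))y$. Apply Lemma \ref{spectral} to $g_j$ with $W=y_j^2-2q_j$, and let $j\to\infty$. This gives \eqref{Sc} and completes the proofs of Theorems \ref{holder} and \ref{smooth}.
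\end{proof}

\end{document}
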